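\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\lev}{\mathrm{lev}}

\begin{document}
\title{The Geometry of Non-Preemptive Scheduling:\\ Flow Time with a Constant Factor More Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jobs with release times are to be run without preemption on $m$ identical machines so as to minimize weighted flow time. This problem is NP-hard to approximate within a polynomial factor. The known constant-factor algorithms need either faster machines or a nearly logarithmic factor more machines.

We show that a constant factor more machines, of the same speed, is enough. Our randomized polynomial-time algorithm uses $O(m+\log(1/\epsilon))$ machines, and its expected cost is at most $1+\epsilon$ times the optimum on $m$ machines. For arbitrary monotone cost functions, such as weighted tardiness, we obtain the same cost guarantee on $O(m\log 2m)$ machines.

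Following Bansal and Pruhs, we first choose deadlines. Without preemption, and with time intervals regarded as points in the plane, this becomes a problem of packing quadrants, in which capacity at the points can be bought. We solve it within a factor $2^{O(m)}$, and then remove that factor by random sampling.
\end{abstract}

\section{Introduction}

This paper is about the following offline problem.

\medskip
{\em Non-Preemptive General Scheduling Problem (NGSP):} There are $m$ identical machines and $n$ jobs. Job $j$ has an integer release time $r_j\ge0$, an integer size $p_j\ge1$, and a nondecreasing cost function $f_j$ with values in $\mathbb Z_{\ge0}\cup\{\infty\}$ that can be evaluated in polynomial time. Each job must run without interruption on one machine, starting no earlier than its release time. The objective is to minimize $\sum_j f_j(C_j)$, where $C_j$ is the completion time of $j$. We write $\OPT$ for the optimum on $m$ machines, and assume that it is finite.

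\medskip
Three special cases have received most of the attention.

\smallskip
{\em Flow Costs:} Here $f_j(t)=w_j(t-r_j)^\gamma$ for a fixed integer $\gamma\ge1$. The case $\gamma=1$ is weighted flow time.

\smallskip
{\em Weighted Tardiness:} Here $f_j(t)$ is $w_j$ times the amount by which $t$ exceeds a due date.

\smallskip
{\em Hard Deadlines:} Here $f_j(t)$ is $0$ up to a deadline and $\infty$ afterwards.

\medskip
Even unweighted flow time on one machine is NP-hard to approximate within $n^{1/2-\epsilon}$ \cite{KTW}. Phillips, Stein, Torng and Wein \cite{PSTW} therefore gave the algorithm more resources than the optimum, and showed that a logarithmic factor more machines suffices for flow time. The natural question is whether a constant factor suffices. If the extra resource is speed, Bansal et al.\ \cite{BCK} showed that it does on one machine. For extra machines the question has remained open. To our knowledge, no polynomial-time algorithm with $O(m)$ unit-speed machines was known to achieve even the ratio $n^{o(1)}$, already for $m=1$ and unit weights.

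The results for speed do not transfer, because several slow machines cannot imitate a fast one. For example, $n$ jobs released at time $0$, the $i$th with size and deadline $2^i$, fit on one machine of speed $2$ but need $n$ machines of speed $1$.

\subsection{Our Results}

Our main result answers the question for every $m$ and for arbitrary weights.

\begin{thm}\label{flow}
For flow costs and $0<\epsilon\le1$, there is a randomized algorithm that runs in time polynomial in the input size and $1/\epsilon$, always uses $O(m+\log(1/\epsilon))$ machines, and has expected cost at most $(1+\epsilon)\OPT$.
\end{thm}

For arbitrary costs our bound on the number of machines has an extra factor $\log 2m$, but it no longer depends on $\epsilon$.

\begin{thm}\label{general}
For NGSP and $0<\epsilon\le1$, there is a randomized algorithm that runs in time polynomial in the input size and $1/\epsilon$, always uses $O(m\log 2m)$ machines, and has expected cost at most $(1+\epsilon)\OPT$. If each $f_j$ has polynomially many steps, the expected cost is at most $\OPT$.
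\end{thm}

The hidden constants are large, and we have not tried to reduce them.

For preemptive scheduling on one machine, Bansal and Pruhs \cite{BP} choose deadlines rather than a schedule, and express feasibility by one constraint for each time interval, viewed as a point in the plane. We also choose deadlines, with different constraints that can be viewed in a similar way.

A {\em node} is a dyadic interval $[i2^k,(i+1)2^k)$, with $i,k\in\mathbb Z$, inside a fixed dyadic interval called the {\em root}. A {\em placement} of job $j$ is an interval $[s,s+p_j)$ with $s\ge r_j$. An interval $[s,e)$ {\em straddles} the node $[a,b)$ if $s<a$ and $b<e$. Thus a node is a point $(a,b)$, and a placement is a quadrant containing the nodes that it straddles. A node that needs many machines for its own jobs can lie in only a few quadrants. Its capacity can be raised, at a price, by delaying those jobs. This leads to a problem that we call layered quadrant packing (LQP).

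\medskip
{\em Definition of the LQP Problem:} The input is an instance of NGSP in which each job also has a base deadline $D_j$ and a {\em hull} $Q_j$. The hull is a node that contains $[r_j,D_j)$ and is at most $6$ times as long. A solution gives each node a {\em level} $\lev(Q)\in\{0,\dots,m\}$, monotone under inclusion, and each job a deadline $d_j\ge D_j$. The level of job $j$ is $\lev(Q_j)$, and its {\em region} is the largest node of that level containing $Q_j$. Each job is either {\em postponed}, meaning that $d_j$ is the right end of its region, or receives a placement $I_j\subseteq[r_j,d_j)$. For every $\ell$, each node $Q$ may be straddled by at most
\[ C\cdot\max\{0,\ \ell-\lev(Q)\} \]
placements of level $\ell$ jobs, where $C$ is a sufficiently large integer constant. The cost is $\sum_j f_j(d_j)$.

\medskip
We construct a solution of LQP one level at a time. A linear program for level $\ell$ buys capacity at prices computed from the lower levels. Each level loses a constant factor, so the total loss is $2^{O(m)}$.

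The constraints of LQP do not relate jobs of different levels, so its placements may need about $m^2$ machines. We show that the same deadlines can be met with far fewer. Roughly, a job that collides with a job of lower level is moved to a spare machine near that job, and its volume is charged to that job.

Finally we remove the factor $2^{O(m)}$. Independent rounding of the time-indexed linear program onto $O(m)$ machines fails for each job with probability exponentially small in $m$. Only the failed jobs are given to the expensive algorithm.

\subsection{A Single Machine}

For $m=1$, Theorem \ref{general} says that an absolute constant number of machines comes within $1+\epsilon$ of the optimum, for every monotone cost function. For weighted tardiness, the algorithm of \cite{BCK} needs both extra machines and extra speed, and loses a constant factor in cost.

\subsection{Related Results}

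Without extra resources, total flow time can be approximated within $O(\sqrt n)$ on one machine \cite{KTW}. On $m$ machines the ratio $O(\sqrt{n/m}\log(n/m))$ of \cite{LR} was recently improved to $O(\sqrt{n/m})$ \cite{GSYZ}. The algorithms of \cite{PSTW} multiply the number of machines by $O(\log n)$ for total flow time, and by the logarithm of the ratio of job sizes for weighted flow time. Randomized rounding \cite{RT} needs a factor $O(\log n/\log\log n)$. With $k$ machines against one, the ratio $O(n^{1/k})$ is achievable for total flow time, even online \cite{ES}. With constant extra speed, constant ratios were obtained in polynomial time for weighted flow time on one machine \cite{BCK}, and in quasi-polynomial time for several objectives on $m$ machines \cite{ILMT}.

The case of hard deadlines is known as machine minimization. Chuzhoy et al.\ \cite{CGKN} schedule any feasible instance on $O(m^2)$ machines; see \cite{MS,Cube} for recent work. Such an algorithm does not by itself help with a min-sum objective, since cheap feasible deadlines must be found first.

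Besides choosing deadlines first, as in \cite{BP}, we borrow several ideas. Forbidding a placement to contain another job's window is from \cite{CGKN}. Limiting the jobs that run across an interval by a recursive bound for the jobs inside it was proposed by Chuzhoy and Codenotti \cite{CC}, whose analysis was later withdrawn and is not used here. Charging a placement for the jobs released during it is from \cite{BCK}. Random rounding followed by discarding jobs is a standard method, used for throughput in \cite{ILM}. We also use filtering \cite{LV}, the rounding methods of \cite{LST,ST}, and two tools from analysis: Whitney decompositions and the one-third shift of the dyadic grid.

\medskip
{\em Organization:} Section \ref{sec:coarse} shows that a $2^{O(m)}$-approximation suffices. Section \ref{sec:round} develops the rounding tools. Section \ref{sec:reduce} reduces NGSP to LQP, and Section \ref{sec:lp} solves LQP. Sections \ref{sec:exposed} and \ref{sec:sheltered} turn a solution of LQP into a schedule.

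\section{The Reduction to a Coarse Approximation}\label{sec:coarse}

In this section we derive Theorems \ref{flow} and \ref{general} from the following statement, whose proof takes up the rest of the paper.

\begin{thm}\label{coarse}
There is a deterministic polynomial-time algorithm that finds a schedule of cost at most $\alpha\cdot\OPT$, where $\alpha=2^{O(m)}$. It uses $O(m)$ machines for flow costs, and $O(m\log2m)$ machines for arbitrary costs.
\end{thm}

Intervals are half-open unless stated otherwise. The {\em load} at time $t$ of a family of intervals is the number, or total weight, of those containing $t$. The load of the family is the maximum over $t$. A family of load $\beta$ splits into $\beta$ families of disjoint intervals, so we regard a schedule as one placement per job and bound its load. A {\em fractional schedule} gives each job weights, summing to $1$, on finitely many placements.

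We allow non-integer start times and put $f_j(t)=f_j(\lceil t\rceil)$. Rounding all start times down at the end keeps disjoint placements disjoint and raises no cost. We assume $m\le n$. Some optimal schedule ends by time $H=\max_j r_j+\sum_jp_j$, and all times that we consider are $O(mH)$.

We round each positive finite cost up to the next number of the form $\lfloor(1+\epsilon)^i\rfloor$, so that each $f_j$ has polynomially many steps. This is skipped if it already holds. From now on $f_j$ and $\OPT$ refer to the rounded costs. The only property of flow costs that we need is
\begin{equation}\label{growth}
f_j(r_j+\Lambda p_j)\le 2\Lambda^\gamma f_j(r_j+p_j)\qquad\text{for integers }\Lambda\ge1 .
\end{equation}

The next lemma keeps our linear programs small. Suppose that polynomially many {\em breakpoints}, including all release times and all steps of the costs, divide the time horizon into pieces. A placement $[s,e)$ starts in the piece from $a$ to $b$ if $a\le s<b$, and ends in it if $a<e\le b$. These two pieces determine its cost. They also determine whether it straddles, or lies in, any node whose ends are breakpoints.

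\begin{lemma}\label{cand}
One can list polynomially many {\em candidate} placements with the following property. For every schedule $\sigma$ of a subset of the jobs with load at most $\ell$, where $\ell\ge1$, there is a fractional schedule on candidates with load at most $5\ell$ in which each job starts and ends in the same pieces as in $\sigma$.
\end{lemma}
\begin{proof}
If $\sigma$ runs $j$ within one piece $E$, spread $j$ evenly over $q=\min\{n,\lfloor|E|/p_j\rfloor\}$ consecutive placements at the start of $E$. As $1/q\le1/n+2p_j/|E|$, these jobs have load at most $1+2\ell$. For the other jobs, use one fixed candidate for each job and each possible pair of pieces. If such a candidate meets a piece, then the original placement has an end of that piece in its interior. So these jobs have load at most $2\ell$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{flow} and \ref{general}]
Let $c_j$ be the cost of $j$ in an optimal schedule, and let $x^*$ be the fractional schedule that Lemma \ref{cand} gives for it. Compute a cheapest fractional schedule $x$ on candidates with load at most $10m$. Sample a placement for each job independently from $x$, and let $b_j$ be its cost. Then $B=\sum_j\mathbb E[b_j]\le\OPT$.

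Order the jobs by nonincreasing size, and fix an integer $g\ge110m$. A job {\em fails} if its sample meets the samples of at least $g$ earlier jobs. The other jobs keep their samples. These have load at most $g$, since the last of them to contain a given time meets all the others that do.

An earlier sample that meets $[s,e)$ contains either $s$ or the times just before $e$. So, given the sample of $j$, the expected number of earlier samples meeting it is at most $20m$. The conditional probability that $j$ fails is therefore at most $(20m)^g/g!\le2^{-g}$.

For flow costs, apply Theorem \ref{coarse} to the failed jobs, on new machines. Their optimum is at most the sum of their $c_j$. The total expected cost is thus at most $(1+\alpha2^{-g})\OPT$. Taking $g=O(m+\log(1/\epsilon))$ and rescaling $\epsilon$ proves Theorem \ref{flow}.

For arbitrary costs, apply Theorem \ref{coarse} to the failed jobs with the cost functions $(f_j-b_j)^+$. The total expected cost is at most
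\[ B+\alpha2^{-g}\Delta,\qquad\text{where }\Delta=\sum_j\mathbb E[(c_j-b_j)^+]. \]
To bound $\Delta$, let $x'$ be the fractional schedule in which $j$ keeps its sample if $b_j\le c_j$, and follows $x^*$ otherwise. It has load at most $15m$ and cost $\OPT-\Delta$. Then $(x'+x^*)/2$ has load at most $10m$, so $B\le\OPT-\Delta/2$ by the choice of $x$. For a suitable $g=O(m)$ we have $\alpha2^{-g}\le1/2$, and the expected cost is at most $\OPT$.
\end{proof}

\section{Rounding Fractional Schedules}\label{sec:round}

In this section each job has a {\em window} $W_j$ in which it must be placed, and a node $Q_j$, its hull, that meets $W_j$ and satisfies $|Q_j|\le6|W_j|$. For a fractional or integral schedule $x$, let $x(Q)$ be the total weight of the placements that straddle $Q$. The load at time $t$ equals $x(Q)$ for a tiny node $Q$ just to the right of $t$, so bounds for nodes imply bounds for loads. Our goal is the following theorem.

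\begin{thm}\label{round}
Given a fractional schedule $x$, one can select in polynomial time a placement $O_j$ from the support of each job, and compute a schedule $y$, such that:
\begin{enumerate}
\item[(a)] $y$ includes every job whose hull is not straddled by a selected placement;
\item[(b)] $y(Q)=O(x(Q)+1)$ for every node $Q$;
\item[(c)] $y(Q)=0$ if no selected placement straddles $Q$.
\end{enumerate}
\end{thm}

We begin with three facts about quadrants and nodes. Throughout, $A=2^9$.

\begin{lemma}\label{witness}
Suppose that each interval in a finite weighted family straddles a node that is straddled by weight at most $\beta$. Then the family has load at most $3\beta$.
\end{lemma}
\begin{proof}
Choose such a node for each interval, and keep the inclusion-minimal ones. They are disjoint, and each interval straddles one of them. An interval containing $t$ therefore straddles the kept node containing $t$, or the nearest one to the left of $t$, or the nearest one to the right.
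\end{proof}

\begin{lemma}\label{merge}
Given a finite family of intervals, one can compute a family of intervals, called {\em bins}, with load at most $2$, such that each given interval lies in a bin, and each node straddled by a bin is straddled by a given interval.
\end{lemma}
\begin{proof}
Repeatedly replace two intersecting intervals by their union, provided that every node straddled by the union is straddled by one of the two. At the end no interval contains another. Suppose that three intervals $[s_i,e_i)$ share a point, so that $s_1<s_2<s_3<e_1<e_2<e_3$. The first two were not merged, so there is a node $[a,b)$ with $s_1<a\le s_2$ and $e_1\le b<e_2$. Likewise there is a node $[a',b')$ with $s_2<a'\le s_3$ and $e_2\le b'<e_3$. Then $a<a'<b<b'$, which is impossible for dyadic intervals.
\end{proof}

\begin{lemma}\label{median}
Suppose that at least half the weight of job $j$ starts in the union of two intervals of length $Ap_j$. Then one can find a placement in its support such that each node it straddles is straddled by weight $\Omega(1)$ of $j$.
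\end{lemma}
\begin{proof}
Let $g$ be the power of two in $(p_j/4,p_j/2]$. Group the placements $[s,e)$ by the pair $(i,i')$ with $ig\le s<(i+1)g$ and $i'g<e\le(i'+1)g$; note that $i'>i$. Some group has weight $\Omega(1)$. Take its weighted median by start time, and let $[a,b)$ be a node that the median straddles.

If $a\ge(i+1)g$, all later placements of the group also straddle the node. Otherwise $ig<a<(i+1)g$, and being dyadic the node has $b\le(i+1)g\le i'g$. Then all earlier placements of the group straddle it. In both cases half the weight of the group does.
\end{proof}

Next we give conditions under which a bound on volume yields a schedule. Job $j$ {\em fits} an interval $V$ if $V\subseteq W_j$ and $p_j\le|V|$. Below, $\beta\ge1$.

\begin{lemma}\label{cell}
Suppose that jobs are assigned fractionally to intervals that they fit, and each interval $V$ receives total size at most $\beta|V|$. Then they can be assigned integrally and scheduled so that the jobs of each $V$ run inside $V$ with load $O(\beta)$.
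\end{lemma}
\begin{proof}
By \cite{LST,ST}, a fractional assignment can be rounded within its support so that the size received by each $V$ grows by at most the largest job fractionally assigned to it. So $V$ receives at most $(\beta+1)|V|$. First fit packs these jobs into at most $2\beta+3$ copies of $V$.
\end{proof}

A set of jobs is {\em $\beta$-sparse} if, for every interval $Z$, the jobs with $W_j\subseteq Z$ have total size at most $\beta|Z|$. Enlarging windows preserves this property.

Let $P$ consist of one or two points, and let $\delta(t)$ be the distance from $t$ to $P$. For $\kappa\ge1$, the {\em $\kappa$-tiles} of $P$ are the maximal dyadic intervals $V$ at distance at least $\kappa|V|$ from $P$. They partition the complement of $P$. Since the parent of a tile violates the distance condition,
\begin{equation}\label{tile}
\delta(t)/(2\kappa+2)<|V|\le\delta(t)/\kappa\qquad\text{for all }t\in V.
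\end{equation}

\begin{lemma}\label{near}
Let $\Lambda\ge A$ and $\rho\ge1$. Suppose that each job in a $\beta$-sparse set has $|W_j|\ge\Lambda p_j$, and that $\delta(t)\le\rho|W_j|$ for all $t\in W_j$. Then the set can be scheduled with load $O(\beta(1+\log\rho/\log\Lambda))$.
\end{lemma}
\begin{proof}
Let $\delta_j$ be the supremum of $\delta$ on $W_j$. As $|P|\le2$, we have $\delta_j\ge|W_j|/4$. Give $j$ the least power $\kappa$ of $\Lambda/256$ with $\delta_j/\kappa\le|W_j|/32$. Then $\kappa\ge8$, and by minimality $\delta_j/\kappa>8|W_j|/\Lambda\ge8p_j$. Only $O(1+\log\rho/\log\Lambda)$ values of $\kappa$ occur, and we treat each separately.

The window $W_j$ has a subinterval of length $|W_j|/8$ on which $\delta\ge\delta_j/2$. By (\ref{tile}), the $\kappa$-tiles meeting this subinterval have lengths between $p_j$ and $|W_j|/32$. So $j$ fits the $O(\kappa)$ tiles inside it, and they have total length at least $|W_j|/16$.

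Take any subset of the jobs, and let $X$ be the union of their windows. Their total size is at most $\beta|X|$. Some of these windows cover $X$ with load at most $2$, so the tiles available to the subset have total length at least $|X|/32$. By the max-flow min-cut theorem, the jobs can be assigned fractionally so that each tile $V$ receives at most $32\beta|V|$. Now apply Lemma \ref{cell}.
\end{proof}

We use this lemma only with $\rho$ and $\Lambda$ polynomial in $m$, so it takes polynomial time.

A bin $B$ {\em accepts} job $j$ if it does not straddle $Q_j$, and either
\[ |W_j\cap B|\ge Ap_j,\qquad\text{or}\qquad |W_j\cap B|\ge p_j\ \text{ and }\ |B|\le2Ap_j. \]

\begin{lemma}\label{bin}
Suppose that $B$ accepts a set of jobs that is $\beta$-sparse for the windows $W_j\cap B$. Then the set can be scheduled inside $B$ with load $O(\beta)$.
\end{lemma}
\begin{proof}
At most $2A\beta$ jobs have $|B|\le2Ap_j$, and each gets its own machine. For the others, let $P$ be the ends of $B$. If $W_j\not\subseteq B$, then $W_j\cap B$ shares an end with $B$. If $W_j\subseteq B$, then $Q_j$ meets $B$ without being straddled, so its closure contains an end of $B$. In both cases Lemma \ref{near} applies to the windows $W_j\cap B$, with $\rho=7$ and $\Lambda=A$.
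\end{proof}

\begin{proof}[Proof of Theorem \ref{round}]
Call a placement of $j$ {\em deep} if $W_j$ extends at least $Ap_j$ beyond it on both sides. If at most half the weight of $j$ is deep, use the placement from Lemma \ref{median} both as $O_j$ and in $y$. These jobs contribute $O(x(Q))$ to $y(Q)$.

For the remaining jobs keep only the deep placements and rescale, obtaining $x'\le2x$. The {\em class} of a placement is the least integer $c\ge0$ such that it straddles a node $Q$ with $x(Q)\le2^c$.\footnote{To compute the class it suffices to inspect the maximal straddled nodes, of which there are $O(1)$ of each length. In our applications all endpoints can be taken to be multiples of $1/6$, so nodes shorter than $1/32$ can be ignored.} By Lemma \ref{witness}, class $c$ has load at most $6\cdot2^c$ in $x'$.

For each $c$ and $i$, list the class $c$ placements with length in $(2^{i-1},2^i]$ by start time. Cut each list into consecutive buckets of weight $1$, splitting placements where needed; the last bucket may be lighter. Then $x'$ is a fractional matching of the jobs into the buckets, so an integral matching exists. Let $O_j$ be a placement of $j$ in its bucket.

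Consider the selected class $c$ placements inside an interval $Z$. They come from lists with $2^i<2|Z|$. If weight $w_i$ of such a list starts in $Z$, then at most $w_i+2$ of its selected placements do. All this weight lies within an interval of length $3|Z|$. So the selected class $c$ placements inside $Z$ have total length at most
\begin{equation}\label{volume}
\sum_i2^i(w_i+2)\le2\cdot6\cdot2^c\cdot3|Z|+8|Z|\le44\cdot2^c|Z|.
\end{equation}

Apply Lemma \ref{merge} to the selected placements of each class. Send each job whose hull is not straddled by a selected placement to a bin $B$ of its class containing $O_j$. This bin does not straddle $Q_j$. As $O_j$ is deep, either $B\subseteq W_j$ or $|W_j\cap B|\ge Ap_j$, so $B$ accepts $j$. By (\ref{volume}) and Lemma \ref{bin}, the jobs of a class $c$ bin can be scheduled inside it with load $O(2^c)$. This gives (a) and (c).

A bin of class $c\ge1$ straddles $Q$ only if a class $c$ placement does, and then $x(Q)>2^{c-1}$. At most two bins of each class straddle $Q$. Summing over $c$ gives (b).
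\end{proof}

\section{The Reduction from NGSP to LQP}\label{sec:reduce}

We now begin the proof of Theorem \ref{coarse}. The reduction gives each job a base deadline, schedules some jobs at once, and passes the rest to LQP.

\medskip
{\em Base Deadlines:} By Lemma \ref{cand} we can compute a fractional schedule with load at most $5m$ and cost at most $\OPT$. For each job keep the placements that cost at most twice its average, and rescale. This gives a fractional schedule $x$ with load at most $10m$. Let $D_j$ be the latest end of a kept placement of $j$. Then $\sum_jf_j(D_j)\le2\OPT$.

For arbitrary costs put $\Lambda=A$. By Lemma \ref{median}, the jobs with $D_j-r_j<Ap_j$ can be scheduled by their base deadlines with load $O(m)$, and we remove them. For flow costs put $\Lambda=Am$, and raise each $D_j$ to at least $r_j+\Lambda p_j$. By (\ref{growth}), $\sum_jf_j(D_j)$ is then at most $(2+2\Lambda^\gamma)\OPT$. In both cases every remaining {\em base window} $[r_j,D_j)$ has length at least $\Lambda p_j$. This is the only step in which the two cases are treated differently.

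\medskip
{\em Hulls:} The root is $[0,L)$, where $L$ is the least power of two with $L\ge6\max_jD_j$. For job $j$, let $2^k$ be the power of two in $[3(D_j-r_j),6(D_j-r_j))$. Since $2^k$ divides $L$, the grids $2^k\mathbb Z$ and $2^k\mathbb Z-L/3$ are at distance $2^k/3$. So the interior of the base window misses one of them.

Split the jobs into two sets accordingly, and translate the second set, with its cost functions, by $L/3$. Every base window now lies in a node $Q_j$ of the corresponding length $2^k$. The two sets are handled on separate machines, and we consider one of them. Write $J(Q)$ for the set of its jobs with $Q_j\subseteq Q$.

\begin{lemma}\label{sparse}
One can compute a monotone function $u$ from nodes to $\{0,\dots,10m\}$, and schedule some jobs in their base windows with load $O(m)$, such that for each $a$ the unscheduled jobs with $u(Q_j)=a$ are $O(1)$-sparse for their base windows.
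\end{lemma}
\begin{proof}
Let $u(Q)$ be the load of $x$ restricted to $J(Q)$, rounded up. Call a placement of $j$ {\em high} if it straddles a node $Q$ with $u(Q)=u(Q_j)$.

For each $a$, take the jobs with $u(Q_j)=a$ for which at most half the weight is high. Delete their high placements and rescale. No remaining placement straddles the hull of one of these jobs, so Theorem \ref{round} schedules all of them. At each time their load is $O(1)$ plus a constant times their load in $x$. The sum over $a$ is $O(m)$.

Now let $u(Q)=a$, and let $x'$ be $x$ restricted to $J(Q)$, so $x'$ has load at most $a$. Suppose that $Q'\subseteq Q$ and $u(Q')=a$. The jobs of $J(Q')$ have load more than $a-1$ somewhere in $Q'$, and none of them straddles $Q'$. Hence $x'(Q')<1$. By Lemma \ref{witness}, the high placements of the jobs in $J(Q)$ with $u(Q_j)=a$ have load at most $3$. So the unscheduled jobs among them have total size at most $6|Q|$.

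Finally, base windows inside an interval $Z$ have their hulls inside an interval of length $13|Z|$. Summing over the maximal such hulls with $u=a$ shows that the set is $78$-sparse.
\end{proof}

The unscheduled jobs form our instance of LQP, and from now on $J(Q)$ refers only to them. Fix an optimal schedule $\sigma^*$, restricted to these jobs, with completion times $C_j^*$. Put $c_j^*=f_j(\max\{C_j^*,D_j\})$. Two statements remain to be proved.

\begin{thm}\label{solve}
A solution of LQP with cost at most $28^m\sum_jc_j^*$ can be computed in polynomial time.
\end{thm}

\begin{thm}\label{realize}
Given a solution of this instance of LQP, one can schedule all its jobs by their deadlines $d_j$, in polynomial time, with load $O(m(1+\log m/\log\Lambda))$.
\end{thm}

Since $\sum_jc_j^*\le\OPT+\sum_jf_j(D_j)$, these imply Theorem \ref{coarse}.

\section{The LP Formulation for LQP}\label{sec:lp}

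This section proves Theorem \ref{solve}. Replace $f_j(t)$ by $f_j(\max\{t,D_j\})$, which does not change the cost of any solution. Call a node {\em occupied} if it contains a hull. There are polynomially many occupied nodes, and we make their ends breakpoints in Lemma \ref{cand}. Write $e_R$ for the right end of a node $R$.

\medskip
{\em Definition of a Plan:} Let $R$ be occupied and $0\le\ell\le m$. A {\em plan} for $(R,\ell)$ has three parts:
\begin{itemize}
\item a deadline $d_j\in[D_j,e_R]$ for each $j\in J(R)$;
\item a schedule $y$ of some of these jobs, meeting their deadlines;
\item a set of {\em requests} $(Q,h)$, where $Q\subseteq R$ is occupied and $0\le h<\ell$.
\end{itemize}
For occupied $Q\subseteq R$, let $\lambda(Q)$ be the least $h$ requested at a node containing $Q$, or $\ell$ if there is none. For unoccupied $Q$ let $\lambda(Q)=0$. We require:
\begin{enumerate}
\item[(P1)] each job with $\lambda(Q_j)=\ell$ is scheduled by $y$ or has $d_j=e_R$;
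\item[(P2)] $y(Q)\le C(\ell-\lambda(Q))$ for every node $Q\subseteq R$.
\end{enumerate}

We compute one plan for each pair, in order of increasing $\ell$. Its {\em price} is
\begin{equation}\label{price}
\Phi(R,\ell)=\sum_{j\in J(R)}f_j(d_j)+\sum_{\text{requests }(Q,h)}\Phi(Q,h).
\end{equation}
For $\ell=0$ the plan sets every deadline to $e_R$, schedules nothing and requests nothing.

Let $\ell\ge1$. For a placement $I$, write $f_j(I)$ for its cost. Let $\pi(I)$ be the sum of $\min_{h<\ell}\Phi(Q,h)$ over the maximal occupied nodes $Q$ that $I$ straddles. The linear program has nonnegative variables $x_{jI}$ for the candidates $I\subseteq R$ of each $j\in J(R)$, variables $v_j$ for postponing $j$, and variables $z_{Qh}$ for the possible requests. With $Z_h(Q)=\sum_{Q\subseteq Q'\subseteq R}z_{Q'h}$, it is
\begin{align*}
\min\quad&\sum_{j,I}(f_j(I)+\pi(I))x_{jI}+\sum_jf_j(e_R)v_j+\sum_{Q,h}2^{\ell-h}\Phi(Q,h)z_{Qh}\\
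\text{s.t.}\quad&v_j+\sum_Ix_{jI}=1\qquad\text{for all }j\in J(R),\\
&x(Q)\le\sum_{h<\ell}Z_h(Q)\qquad\text{for all occupied }Q\subseteq R,\\
&Z_h(Q)\le1\qquad\text{for all occupied }Q\subseteq R\text{ and }h<\ell,\\
&x\text{ has load at most }5\ell.
\end{align*}
The load need only be checked at the starts of candidates. Variables with infinite coefficients are omitted. If the program is infeasible, there is no plan and $\Phi(R,\ell)=\infty$.

\begin{lemma}\label{plan}
A solution of value $\xi$ can be rounded to a plan of price at most $4\xi$.
\end{lemma}
\begin{proof}
For each $h<\ell$ choose a threshold $\theta_h\in(0,2^{h-\ell}]$, and request $(Q,h)$ for the maximal $Q$ with $Z_h(Q)\ge\theta_h$. A uniformly random threshold requests $(Q,h)$ with probability at most $2^{\ell-h}z_{Qh}$. We take the best thresholds, so the last sum in the objective pays for these requests. Whatever requests are added later, $Z_h(Q)<2^{h-\ell}$ holds for every $h<\lambda(Q)$. Hence
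\begin{equation}\label{almost}
x(Q)\le\ell-\lambda(Q)+1\ \text{ if $Q$ is occupied},\qquad x(Q)\le5(\ell-\lambda(Q))\ \text{ otherwise}.
\end{equation}

Let $\xi_j$ be the contribution of $v_j$ and the $x_{jI}$ to the objective. If $f_j(e_R)\le2\xi_j$, set $d_j=e_R$. Otherwise, by Markov's inequality, the placements with $f_j(I)+\pi(I)\le2\xi_j$ have weight at least $1/2$. Keep these and rescale, and let $d_j$ be the maximum of $D_j$ and their right ends.

Apply Theorem \ref{round} to the latter jobs, with windows $[r_j,d_j)$, to obtain $y$. For each selected placement $O_j$, request the maximal occupied nodes that it straddles, each with the value of $h$ that attains the minimum in $\pi(O_j)$. Job $j$ adds at most $2\xi_j$ to the price through its deadline, and at most $2\xi_j$ through these requests.

Every node straddled by a selected placement now has $\lambda(Q)<\ell$. So Theorem \ref{round}(a) gives (P1). By part (c), $y(Q)>0$ implies $\ell-\lambda(Q)\ge1$, and then part (b) and (\ref{almost}) give (P2) with an absolute constant $C$.
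\end{proof}

Let $\lev^*(Q)$ be the load of the placements of $\sigma^*$ that lie inside $Q$, and let $c^*(Q)=\sum_{j\in J(Q)}c_j^*$.

\begin{lemma}\label{induct}
If $R$ is occupied and $\lev^*(R)\le\ell\le m$, then $\Phi(R,\ell)\le28^\ell c^*(R)$.
\end{lemma}
\begin{proof}
A job of $J(R)$ that $\sigma^*$ does not place inside $R$ completes after $e_R$, so $f_j(e_R)\le c_j^*$. For $\ell=0$ this covers all jobs of $J(R)$ and proves the claim.

For $\ell\ge1$ we use induction and exhibit a solution of the linear program. Set $v_j=1$ for the jobs just mentioned. Let $\sigma$ be $\sigma^*$ restricted to the other jobs of $J(R)$, and obtain $x$ from $\sigma$ by Lemma \ref{cand}. For each $h<\ell$, set $z_{Qh}=1$ on the maximal occupied $Q\subseteq R$ with $\lev^*(Q)\le h$.

A placement that straddles $Q$ runs throughout $Q$ and does not lie inside it. So for occupied $Q$,
\begin{equation}\label{cap}
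x(Q)=\sigma(Q)\le\ell-\lev^*(Q)=\sum_{h<\ell}Z_h(Q),
\end{equation}
and the solution is feasible. The terms involving $f_j$ add up to at most $c^*(R)$. By induction, the terms involving $z$ add up to at most $\sum_{h<\ell}2^{\ell-h}28^hc^*(R)$.

It remains to bound the terms $\pi(I)$, which are the same for $x$ as for $\sigma$. Let $Q$ be a maximal occupied node straddled by a placement $I$ of $\sigma$, and let $h=\lev^*(Q)$. By (\ref{cap}) we have $h<\ell$, so $Q$ contributes at most $28^hc^*(Q)$ to $\pi(I)$. Charge $28^hc_k^*$ of this to each $k\in J(Q)$.

For fixed $k$ and $h$, the charges come from distinct placements. Their nodes all contain $Q_k$, so all these placements straddle the smallest of the nodes. By (\ref{cap}) there are at most $\ell-h$ of them. The value of the solution is therefore at most
\[ c^*(R)\Big(1+\sum_{h<\ell}\big(\ell-h+2^{\ell-h}\big)28^h\Big)\le7\cdot28^{\ell-1}c^*(R), \]
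and Lemma \ref{plan} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solve}]
Start with the request $(\text{root},m)$. For $\ell=m,\dots,0$, take the maximal nodes $R$ for which $(R,\ell)$ has been requested, {\em activate} their plans, and add the requests of these plans. By (\ref{price}) and Lemma \ref{induct}, the deadlines in all active plans together cost at most $\Phi(\text{root},m)\le28^m\sum_jc_j^*$. In particular all these plans exist.

For occupied $Q$, let $\lev(Q)$ be the least $h$ requested at a node containing $Q$. Give unoccupied nodes level $0$. This function is monotone, and $\lev\le\lambda$ for each active plan.

A job $j$ of level $\ell$ has its hull in exactly one node $R$ whose plan for $\ell$ is active, and $R$ is the region of $j$. In that plan $\lambda(Q_j)=\ell$. Give $j$ its deadline and its placement from this plan; by (P1), it is postponed if it has no placement. The nodes active for one $\ell$ are disjoint and contain their own placements. So (P2) gives the constraints of LQP.
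\end{proof}

\section{Scheduling Exposed Jobs}\label{sec:exposed}

This section and the next prove Theorem \ref{realize}. Let $W_j=[r_j,d_j)$. We divide the jobs into exposed and sheltered ones. The exposed jobs are scheduled by sparsity alone, without using their placements.

The {\em zone} of job $j$ is the largest node containing $Q_j$ on which both $\lev$ and $u$ have the same values as on $Q_j$. It lies inside the region of $j$. Along a chain of nested zones $\lev+u$ strictly increases, so each time lies in at most $11m+1$ zones. Thus a constant load inside every zone adds up to load $O(m)$. Let $S_R$ be the set of jobs with zone $R$. By Lemma \ref{sparse}, it is $O(1)$-sparse for any windows that contain the base windows.

Fix a zone $R$, and let $\delta$ be the distance to its ends. The {\em tiles of $R$} are the $12$-tiles of its ends that lie inside $R$. Divide each tile into $M$ equal {\em blocks}, where $M$ is the least power of two with $M\ge Am^2$.

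The {\em marks} of $R$ are its ends, the ends of its blocks, and two more points for each block $U$ that contains a hull of a job of $S_R$. These two are the smallest right end $a_U$ and the largest left end $b_U$ of such a hull. A job of $S_R$ is {\em exposed} if the closure of $Q_j\cup W_j$ contains a mark of $R$, and {\em sheltered} otherwise. Every postponed job is exposed, since its window reaches the right end of its zone.

\begin{lemma}\label{exposed}
The exposed jobs of $S_R$ can be scheduled inside $R$ with load $O(1+\log m/\log\Lambda)$.
\end{lemma}
\begin{proof}
Use the windows $W_j'=W_j\cap R$, which contain the base windows. The jobs with $\delta\le100M|W_j'|$ throughout $W_j'$ are handled by Lemma \ref{near}, with $\rho=100M$.

Assign every other exposed job to a mark $z$ in the closure of $Q_j\cup W_j'$. All of $W_j'$ is within $7|W_j'|$ of $z$. So Lemma \ref{near}, with $P=\{z\}$, schedules the jobs of each mark with load $O(1)$.

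If such a job runs at time $t$, then $\delta(t)\ge99M|W_j'|$, and hence $|t-z|\le\delta(t)/(14M)$. By (\ref{tile}), the blocks within this distance of $t$ have length at least $\delta(t)/(28M)$. So only $O(1)$ marks contribute to the load at $t$.
\end{proof}

Summing over the zones gives the bound of Theorem \ref{realize} for the exposed jobs.

\section{Scheduling Sheltered Jobs}\label{sec:sheltered}

It remains to schedule the sheltered jobs with load $O(m)$. All jobs in this section are sheltered unless stated otherwise, so each has a placement $I_j$. We first arrange these placements on $O(m)$ tracks, on which only jobs of different levels collide. We then resolve the collisions.

\begin{lemma}\label{tracks}
The jobs can be divided among $O(m)$ {\em tracks}, each with a number $h$, such that:
\begin{enumerate}
\item[(T1)] jobs of the same level on the same track have disjoint placements;
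\item[(T2)] on a track with number $h$, every job has level at least $h$, and no placement straddles a node of level at least $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Create $12C$ tracks for each $h=1,\dots,m$, and consider the jobs of level $\ell$. Let $\eta_j$ be the largest level of a node straddled by $I_j$. The constraints of LQP give $\eta_j<\ell$. By Lemma \ref{witness}, the placements with $2^c\le\ell-\eta_j<2^{c+1}$ have load at most $6C\cdot2^c$, so they split into that many families of disjoint intervals.

Put these families on distinct tracks whose numbers satisfy $2^{c-1}<\ell+1-h\le2^c$. Each such $h$ has $\eta_j<h\le\ell$ for all of these jobs. There are at least $2^{c-1}$ such numbers, so there are enough tracks. Different values of $c$ use different numbers.
\end{proof}

The two {\em sides} of a tile $V$ of a zone $R$ are the intervals of length $|V|$ immediately to its left and right. They lie in $R$, and by (\ref{tile}) their points satisfy $11|V|\le\delta(t)\le27|V|$. So the sides of one zone have load $O(1)$, and the sides of all zones have load $O(m)$. Tiles of different zones are regarded as different. A sheltered job $k$ has its window inside one block of its zone; let $V_k$ be the tile containing this block.

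\begin{lemma}\label{shelter}
Let $k$ be a sheltered job.
\begin{enumerate}
\item[(a)] Every placement on the track of $k$ that meets $I_k$ lies in $V_k$ and has length at most $|V_k|/M$.
\item[(b)] If $j$ has higher level than $k$ and $W_j$ meets $V_k$, then $W_j$ contains a side of $V_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ and $U$ be the zone and block of $k$. The mark $a_U$ is at most the right end of $Q_k$, and $b_U$ is at least its left end. As $k$ is sheltered, $a_U$ lies to the left of $W_k$ and $b_U$ lies to the right. Thus $U$ contains a node of level $\lev(Q_k)$ on each side of $W_k$. An interval that meets $I_k$ and leaves $U$ straddles one of the two, which (T2) forbids. This proves (a).

For (b), monotonicity gives $Q_j\not\subseteq R$. If $Q_j$ strictly contains $R$, then $|W_j|\ge|R|/3\ge3|V_k|$. If $Q_j$ is disjoint from $R$, then $r_j\notin R$, and so $|W_j|\ge12|V_k|$. An interval of length at least $3|V_k|$ that meets $V_k$ contains one of its sides.
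\end{proof}

Call $j$ {\em blocked} if $I_j$ meets the placement of a job $k$ of lower level on its track. The unblocked jobs on a track have disjoint placements, by (T1). They keep these placements, at total load $O(m)$.

For each blocked job $j$ choose such a $k$, and call $V_k$ the {\em home} of $j$. Choose also a side of the home that lies in $W_j$. Apply Lemma \ref{merge} to the placements on each track, and let $B_j$ be a bin of the track containing $I_j$. By (T2), no bin straddles the hull of a job on its track.

The bin $B_j$ need not accept $j$, because $I_j$ may be near an end of $W_j$. The next lemma repairs this by letting $j$ use the position of a similar job.

\begin{lemma}\label{proxy}
One can schedule some blocked jobs with load $O(m)$, and give each other blocked job $j$ a {\em proxy} $k$, with distinct jobs having distinct proxies, such that:
\begin{enumerate}
\item[(a)] $k$ has the same track and level as $j$, and $p_k\ge p_j/2$;
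\item[(b)] $I_k\subseteq W_j$, and $B_k$ accepts $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
A blocked job with $|B_j|\le2Ap_j$ is its own proxy. Group the other blocked jobs by track, level, home, chosen side and $\lfloor\log_2p_j\rfloor$. The placements in a group are disjoint and lie in the home $V$.

Suppose that the chosen side is the left one; the other case is symmetric. Number the jobs of the group $j_1,j_2,\dots$ from left to right. For $i>2A$, the proxy of $j=j_i$ is $k=j_{i-2A}$. Clearly (a) holds.

The window $W_j$ contains the left side of $V$, the placement $I_j$, and everything between them. So it contains $I_k$. It extends at least $|V|\ge Ap_j$ to the left of $I_k$. To the right of $I_k$ it contains $2A$ disjoint placements of length at least $p_j/2$. Also $|B_k|>2Ap_k\ge Ap_j$. Hence $|W_j\cap B_k|\ge Ap_j$, which gives (b).

Assign the first $2A$ jobs of each group to their chosen side. By Lemma \ref{shelter}(a), their sizes are at most $|V|/M$. Summing over the size classes, the $O(m)$ tracks and the $m$ levels, each side receives total size $O(m^2|V|/M)=O(|V|)$. By Lemma \ref{cell} this needs load $O(1)$ in each side, and $O(m)$ in all.
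\end{proof}

\begin{lemma}\label{last}
The jobs with proxies can be scheduled with load $O(m)$.
\end{lemma}
\begin{proof}
By (T1), the jobs of a track whose placements contain a time $t$ have distinct levels. Order them by increasing level, and call this the {\em stack} of the track at $t$. Let $j$ have proxy $k$, and let $F_j$ be the set of times in $I_k$ at which $k$ is first in its stack.

If $|F_j|\ge p_k/2$, send $j$ to the bin $B_k$, which accepts it. The sets $F_j$ on one track are disjoint, because proxies are distinct. Moreover $F_j\subseteq W_j\cap B_k$ and $|F_j|\ge p_j/4$. So the jobs sent to a bin $B$ are $4$-sparse for the windows $W_j\cap B$. Lemma \ref{bin} schedules them with load $O(1)$ per track.

Otherwise $|I_k\setminus F_j|\ge p_j/4$. For each $t\in I_k\setminus F_j$, let $k'$ be the job just before $k$ in the stack at $t$. By Lemma \ref{shelter}(a), $p_j\le2p_k\le2|V_{k'}|/M\le|V_{k'}|$. The window $W_j$ contains $t$, so by Lemma \ref{shelter}(b) it contains a side of $V_{k'}$. Thus $j$ fits this side, and we say that $j$ {\em charges} the pair $(k',t)$ to it. Assign $j$ fractionally to sides, in proportion to the measure of the times that it charges to each. The size that a side receives from $j$ is at most $4$ times that measure.

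Each pair $(k',t)$ is charged at most once: it determines $k$ as the next job in the stack, and $k$ determines $j$. So the sides of a tile $V$ of a zone $R$ receive total size at most
\[ 4\sum_{k'\in S_R:\ W_{k'}\subseteq V}p_{k'}=O(|V|), \]
by the sparsity of $S_R$. Lemma \ref{cell} gives load $O(1)$ in each side, and $O(m)$ in all.
\end{proof}

Only the tiles and blocks that meet a job in the ways described above need to be constructed, so all steps take polynomial time. This completes the proof of Theorem \ref{realize}, and with it the proofs of Theorems \ref{coarse}, \ref{flow} and \ref{general}.

\end{document}
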